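\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\hyp}{\mathcal{H}}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\opt}{OPT}

\title{Solving Zero-Sum Games with $\Theta(k \log\log k)$ Payoff Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1995, Grigoriadis and Khachiyan showed that a randomized algorithm can find an $\epsilon$-Nash equilibrium of a $k \times k$ zero-sum game after reading $O(\frac{k \log k}{\epsilon^2})$ payoffs. We determine how much of the logarithmic factor is needed. We show that the randomized query complexity of this problem is
\[
\Theta\left(\frac{k}{\epsilon^2} \cdot \log \frac{\log k}{\epsilon}\right)
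\]
for all $\epsilon$ between $k^{-1/2+\eta}$ and a small absolute constant, where $\eta>0$ is any fixed number. In particular, for small constant $\epsilon$ the answer is $\Theta(k \log\log k)$. Our lower bound holds even for games with only two payoff values, and our upper bound holds for every $\epsilon$, even if the queries are noisy. We then apply our algorithm to multi-distribution learning. For $m$ distributions and a finite hypothesis class $\hyp$, we improve the $m \log m$ term in the sample complexity bound of Haghtalab, Jordan, and Zhao. The new bound matches their lower bound whenever $\log|\hyp| \ge (\frac{\log m}{\epsilon})^{\Omega(1)}$.
\end{abstract}

\section{Introduction}

Solving a zero-sum game is one of the basic tasks of optimization and learning. It is also one of the oldest examples of a task that can be carried out without reading most of the input. Grigoriadis and Khachiyan~\cite{GK95} gave a randomized algorithm that finds an $\epsilon$-Nash equilibrium of a $k \times k$ zero-sum game with bounded payoffs by looking at $O(\frac{k \log k}{\epsilon^2})$ of its $k^2$ entries. They also showed that deterministic algorithms need $\Omega(k^2)$ entries.

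Their algorithm runs $O(\frac{\log k}{\epsilon^2})$ rounds of multiplicative weights, and reads one row and one column in each round. The same bound reappears in the work of Clarkson, Hazan, and Woodruff on sublinear optimization~\cite{CHW12}, and in the work of Goldberg and Roth on payoff queries~\cite{GR16}. To the best of our knowledge, it has not been improved. The lower bounds that we know of are of order $\frac{k}{\epsilon^2}$, which is the cost of finding one slightly biased row among $k$ rows~\cite{MT04,CHW12}.

This leaves a gap of $\log k$, and there are reasons to believe in either end of it. On the one hand, $\log k$ is the true cost of learning with $k$ experts. On the other hand, similar logarithms have been removed from best-arm identification~\cite{EMM06} and from the regret of bandit algorithms~\cite{AB10}. The latter result does not apply directly, since its guarantee concerns each fixed row separately, whereas an equilibrium strategy must be good against all rows at once. So, is the algorithm of Grigoriadis and Khachiyan optimal?

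\paragraph{Our contribution}

We show that, for small constant $\epsilon$, neither end of the gap is correct. In Section~\ref{sec:lower} we prove that randomized algorithms need $\Omega(\frac{k}{\epsilon^2} \log \frac{\log k}{\epsilon})$ payoff queries, for $k^{-1/2+\eta} \le \epsilon \le 2^{-14}$. When $\epsilon$ is polynomially small in this range, this shows that the algorithm of Grigoriadis and Khachiyan is optimal. When $\epsilon$ is constant, it gives $\Omega(k \log\log k)$.

Our starting point is the \emph{hidden column} technique of Fearnley and Savani~\cite{FS16}. They plant one strategy that every good solution must take into account, and they show that a strategy that has received few queries could still be the planted one. We plant \emph{many} strategies, in such a way that every one of them matters. The following example gives the intuition. Fill $s = \frac12 \log_2 k$ hidden rows with random bits, and fill all other rows with zeros. Then some column is likely to be entirely zero, so the game has value $0$. However, a hidden row that the algorithm has overlooked will earn about $\frac12$ against its output. If the algorithm makes $b$ queries in each row, then it overlooks about $s \cdot 2^{-b}$ hidden rows, and so it needs $b \ge \log_2 s$.

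In Sections~\ref{sec:regret} and~\ref{sec:upper}, we give an algorithm that uses $O(\frac{k}{\epsilon^2} \log \frac{\log k}{\epsilon})$ queries, which shows that hidden strategies are the only obstacle. It runs multiplicative weights on a small random set of \emph{awake} strategies. The other strategies are queried only occasionally, and are woken if they seem to be doing well. We cannot afford a union bound over all sleeping strategies. Instead, we show that only $(\frac{\log k}{\epsilon})^{O(1)}$ of them ever get ahead of the awake ones, and that it suffices to pay for a union bound over these.

Finally, in Section~\ref{sec:mdl} we consider multi-distribution learning, where the task is to find a predictor that does well on each of $m$ distributions. For a finite class $\hyp$, Haghtalab, Jordan, and Zhao~\cite{HJZ22} showed that $O(\epsilon^{-2}(\log|\hyp| + m \log m))$ samples are sufficient, and that $\Omega(\epsilon^{-2}(\log|\hyp| + m \log \min\{m, \log|\hyp|\}))$ samples are necessary. We close this gap whenever $\log|\hyp| \ge (\frac{\log m}{\epsilon})^{c}$ for a constant $c > 0$, by showing that the lower bound is the correct one.

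\paragraph{Related work}

The payoff query complexity of general bimatrix games was studied by Fearnley, Gairing, Goldberg, and Savani~\cite{FGGS15}, and by Fearnley and Savani~\cite{FS16}. The latter paper uses hidden columns to prove $\Omega(k^2)$ lower bounds against deterministic algorithms, and against randomized algorithms when $\epsilon = O(\frac1k)$. It uses the $O(\frac{k \log k}{\epsilon^2})$ zero-sum algorithm as a black box, in order to obtain approximations for general games. For general games and small constant $\epsilon$, G\"o\"os and Rubinstein proved a lower bound of $k^{2-o(1)}$, which holds even for communication~\cite{GoR18}.

Zero-sum games have also been studied with other kinds of access. Variance reduction gives a better dependence on $\epsilon$ once the whole matrix has been read~\cite{CJST19}. If a query returns a matrix-vector product, then $\tilde O(\epsilon^{-2/3})$ queries suffice~\cite{KOS26}, and Tsuchiya~\cite{T26} has recently given lower bounds in that model that grow with the number of strategies. These results do not determine the number of individual payoffs that must be read.

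The closest relatives of our lower bound come from collaborative and multi-distribution learning~\cite{BHPQ17,CZZ18,HJZ22}, where a logarithmic factor also arises because many sub-problems must all be solved correctly. In our setting the algorithm sees exact payoffs and chooses which ones to see, so we must also rule out strategies that are tailored to the queried entries.

Our algorithm has three known ingredients. The sampled self-play is that of Grigoriadis and Khachiyan. The treatment of sleeping strategies follows Freund, Schapire, Singer, and Warmuth~\cite{FSSW97}, with the update rule of Cesa-Bianchi, Mansour, and Stoltz~\cite{CMS07}. The fact that a random sample of constraints leaves few others violated is the basis of $\epsilon$-nets~\cite{HW87} and of Clarkson's algorithms for linear programming~\cite{C95}.

\section{Preliminaries}
\label{sec:prelim}

\paragraph{Games and Strategies}

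We write $[k] = \{1, \dots, k\}$. A $k \times k$ \emph{zero-sum game} is a matrix $R \in [-1,1]^{k \times k}$. If row $i$ and column $j$ are played, then the column player pays $R_{i,j}$ to the row player. Mixed strategies are probability vectors, written $\x$ for the row player and $\y$ for the column player. We use $R_i$ for row $i$ of $R$, and we write $\y(J) = \sum_{j \in J} \y_j$. The \emph{value} of the game is $v = \min_\y \max_i R_i \y = \max_\x \min_j (\x R)_j$.

\paragraph{Solution Concepts}

A profile $(\x, \y)$ is an \emph{$\epsilon$-Nash equilibrium} if neither player can gain more than $\epsilon$ by deviating. If $\max_i R_i \y - \min_j (\x R)_j \le \epsilon$, then $(\x,\y)$ is an $\epsilon$-Nash equilibrium. In the other direction, every $\epsilon$-Nash equilibrium satisfies
\begin{equation}
\label{eqn:value}
\max_i R_i \y \le v + 2\epsilon.
\end{equation}

\paragraph{Payoff Queries}

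An algorithm is given $k$ and $\epsilon$, and learns about $R$ only through queries. A \emph{payoff query} $(i,j)$ returns $R_{i,j}$. A \emph{noisy query} $(i,j)$ returns a fresh random value in $[-1,1]$ whose mean is $R_{i,j}$, so a payoff query is a special case of a noisy query. The \emph{randomized query complexity} is the least $Q$ such that some algorithm makes at most $Q$ payoff queries and, on every game, outputs an $\epsilon$-Nash equilibrium with probability at least $\frac23$.

\paragraph{Probabilistic Tools}

We use the Azuma--Hoeffding inequality in the following form. Suppose that, given the past, each of $Z_1, \dots, Z_T$ has mean at most $0$ and lies in an interval of length $c$. Then, for $a > 0$,
\begin{equation}
\label{eqn:azuma}
\Pr\Big(\max_{t \le T}\, (Z_1 + \dots + Z_t) \ge a\Big) \le \exp\left(-\frac{2a^2}{Tc^2}\right).
\end{equation}
We also use Bernstein's inequality: a sum of independent variables that have mean $0$, absolute value at most $c$, and total variance at most $V$, exceeds $a$ in absolute value with probability at most $2\exp(-a^2/(2V + \frac23 ca))$. Lastly, we need a standard bound in the opposite direction, which is proved in Appendix~\ref{app:anti}.

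\begin{lemma}
\label{lem:anti}
Let $Z_1, \dots, Z_n \in \{-1, 1\}$ be independent with common mean $\mu$, where $|\mu| \le \frac14$, and let $\y \in \mathbb{R}^n$ be non-negative. Define $W = \sum_j \y_j (Z_j - \mu)$. Then $\Pr(W \ge 0) \ge \frac1{12}$. Moreover, for every $J \subseteq [n]$ and $\lambda \in [0, \frac14]$,
\[
\Pr\big(W \ge \lambda \cdot \y(J)\big) \ge \exp\big(-13(\lambda^2 |J| + 1)\big).
\]
\end{lemma}

\section{An $\Omega(\frac{k}{\epsilon^2} \log \frac{\log k}{\epsilon})$ lower bound against randomized algorithms}
\label{sec:lower}

Throughout this section we fix $\eta \in (0, \frac12)$, and we assume that $k^{-1/2+\eta} \le \epsilon \le 2^{-14}$. We say that an event holds \emph{with high probability} if its probability tends to $1$ as $k$ grows, uniformly in $\epsilon$. We have not tried to optimize any constants. Define
\[
\gamma = 8\epsilon, \qquad s = \frac{\eta \ln k}{26\gamma^2}, \qquad b = \frac{2^{-27} \eta \ln s}{\gamma^2}.
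\]
Note that $\gamma^{-2} \le k^{1-2\eta}$. Hence $s = o(k)$, and $s$ tends to infinity with $k$. Our goal is to show that $b \cdot k$ queries are not enough.

We use the following distribution $\G$ over games with payoffs in $\{-1,1\}$. Each row is independently declared to be \emph{hidden} with probability $\frac sk$, and to be \emph{ordinary} otherwise. The entries are then drawn independently:
\begin{itemize}
\item each entry of an ordinary row has mean $-\gamma$, and
\item each entry of a hidden row has mean $0$.
\end{itemize}

We begin with two properties of the game itself. The first says that a column player who knows the hidden rows can hold all of them down at the same time. This is the reason for our choice of $s$.

\begin{lemma}
\label{lem:value}
With high probability, a game drawn from $\G$ has value at most $-\frac\gamma2$.
\end{lemma}
\begin{proof}
By Chebyshev's inequality, with high probability the number $h$ of hidden rows satisfies $1 \le h \le 2s$. Fix such a set of hidden rows. Say that a column is \emph{good} if its entries in the hidden rows have average at most $-\gamma$. We apply Lemma~\ref{lem:anti} to the negations of these $h$ entries, with $\mu = 0$, $\lambda = \gamma$, uniform weights, and $J = [h]$. This shows that each column is good with probability at least
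\[
\exp\big(-13(2s\gamma^2 + 1)\big) = e^{-13} k^{-\eta}.
\]
The columns are independent, so with high probability the number $g$ of good columns is at least $\frac12 e^{-13} k^{1-\eta}$.

Now condition on the set of good columns, and let $\y$ be uniform on this set. The columns remain independent. In a good column, an entry of an ordinary row still has mean $-\gamma$. An entry of a hidden row has mean at most $-\gamma$, by symmetry among the hidden rows. So~\eqref{eqn:azuma} gives $\Pr(R_i \y \ge -\frac\gamma2) \le \exp(-g\gamma^2/8)$ for every $i$. Since $g\gamma^2 = \Omega(k^\eta)$, a union bound over the rows completes the proof.
\end{proof}

An algorithm can afford to read about $b$ columns in full. The second property says that no good strategy relies heavily on so few columns.

\begin{lemma}
\label{lem:spread}
With high probability, a game drawn from $\G$ has the following property. If $\y$ is a mixed strategy with $\max_i R_i \y \le 0$, then $\y(J) \le \frac1{64}$ for every set $J$ of at most $64b$ columns.
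\end{lemma}
\begin{proof}
Suppose that $\y$ and $J$ violate the property. We first make $\y$ sparse, using the sampling argument of Alth\"ofer~\cite{A94} and Lipton and Young~\cite{LY94}. Let $\z$ be the empirical distribution of $N = \lceil 4\gamma^{-2} \ln k \rceil$ independent samples from $\y$. By~\eqref{eqn:azuma} and a union bound, with positive probability we have $R_i \z \le \gamma$ for all $i$, and also $\z(J) \ge \frac1{64} - \gamma \ge \frac1{128}$.

It therefore suffices to rule out every such $\z$. Fix an empirical distribution $\z$ of $N$ columns that puts probability at least $\frac1{128}$ on some set $J$ with $|J| \le 64b$. Fix also the set of hidden rows. We apply Lemma~\ref{lem:anti} with $\lambda = 384\gamma \le \frac14$. Our choice of $b$ gives
\[
13\lambda^2 |J| \le 13 \cdot 384^2 \cdot 64 \cdot 2^{-27} \cdot \eta \ln s \le \eta \ln k.
\]
Hence each row independently satisfies $R_i \z \ge -\gamma + \frac{\lambda}{128} = 2\gamma$ with probability at least $e^{-13}k^{-\eta}$. The probability that no row does so is at most $\exp(-e^{-13}k^{1-\eta})$. There are at most $k^N = \exp(O(k^{1-2\eta} \ln^2 k))$ choices of $\z$, so the lemma follows from a union bound.
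\end{proof}

For the rest of this section, we fix a deterministic algorithm that makes at most $b \cdot k$ queries and never repeats a query. We run it on a game drawn from $\G$. Let $Q \subseteq [k] \times [k]$ be the set of entries that it queries, and let $\y$ be the column strategy that it outputs. For each row $i$, define
\[
\Lambda_i = \prod_{j \,:\, (i,j) \in Q} (1 - \gamma R_{i,j}).
\]
This is the likelihood of the answers in row $i$ if the row is ordinary, divided by their likelihood if it is hidden. We say that row $i$ is \emph{cleared} if $\Lambda_i > \sqrt s$. The next lemma shows that the algorithm clears few rows. It also shows that the algorithm cannot bias the answers in any column by much.

\begin{lemma}
\label{lem:answers}
With high probability, at most $\frac k{50}$ rows are cleared, and every column $j$ satisfies
\begin{equation}
\label{eqn:column}
\sum_{i \,:\, (i,j) \in Q} (R_{i,j} + \gamma) \ge -2\sqrt{k \ln k}.
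\end{equation}
\end{lemma}
\begin{proof}
Fix the set of hidden rows. At most $\frac k{100}$ rows receive more than $100b$ queries. We may generate the answers in row $i$ by reading an independent sequence $Z_1, Z_2, \dots$ in order. Each factor $1 - \gamma Z_t$ is non-negative, and its mean is either $1$ or $1 + \gamma^2$. So the partial products form a submartingale. By Doob's maximal inequality, the probability that one of the first $\lfloor 100b \rfloor$ partial products exceeds $\sqrt s$ is at most
\[
(1+\gamma^2)^{100b} \cdot s^{-1/2} \le s^{-1/4}.
\]
By Markov's inequality, with high probability this happens in at most $\frac k{100}$ rows. This proves the first claim.

For the second claim, note that column $j$ receives at most $k$ queries, and that each answer has mean at least $-\gamma$ given the earlier answers. By~\eqref{eqn:azuma}, inequality~\eqref{eqn:column} fails with probability at most $k^{-2}$. We finish with a union bound over the columns.
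\end{proof}

We now show that some row beats the output of the algorithm.

\begin{lemma}
\label{lem:beaten}
With high probability, we have $\max_i R_i \y \ge -\frac\gamma8$.
\end{lemma}
\begin{proof}
Let $J$ be the set of columns that receive more than $\frac k{64}$ queries, and note that $|J| \le 64b$. By Lemma~\ref{lem:spread}, the probability that both $\y(J) > \frac1{64}$ and $\max_i R_i \y \le 0$ hold tends to $0$. So we may fix a sequence of queries and answers for which $\y(J) \le \frac1{64}$, and for which the conclusions of Lemma~\ref{lem:answers} hold. All probabilities below are conditioned on this sequence.

Since the algorithm is deterministic, this conditioning just fixes the values of the entries in $Q$. Therefore the rows remain independent, and the unqueried entries of a row have their original distribution once we are told whether the row is hidden. If row $i$ is not cleared, then Bayes' rule shows that it is hidden with probability
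\begin{equation}
\label{eqn:posterior}
\frac{s}{s + (k-s)\Lambda_i} \ge \frac{s}{s + k\sqrt s} \ge \frac{\sqrt s}{2k}.
\end{equation}

Let $a_i = \sum_{j : (i,j) \in Q} \y_j R_{i,j}$ be the part of $R_i \y$ that the algorithm has seen. Let $n_j$ be the number of queries in column $j$. We have $\sum_j \y_j \frac{n_j}{k} \le \y(J) + \frac1{64} \le \frac1{32}$. So, for large $k$, inequality~\eqref{eqn:column} gives
\begin{equation}
\label{eqn:average}
\frac1k \sum_i a_i \ \ge\ -\gamma \sum_j \y_j \frac{n_j}k - 2\sqrt{\frac{\ln k}k} \ \ge\ -\frac\gamma{20}.
\end{equation}
There are two cases to consider.

First, suppose that at least $\ln k$ rows satisfy $a_i \ge \gamma$. Whether or not such a row is hidden, the unseen part of $R_i\y$ has mean at least $-\gamma$. So Lemma~\ref{lem:anti} gives $R_i \y \ge 0$ with probability at least $\frac1{12}$. These events are independent, and hence one of them occurs with high probability.

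Second, suppose that fewer than $\ln k$ rows satisfy $a_i \ge \gamma$. Let $f$ be the fraction of rows with $a_i \ge -\frac\gamma8$. Since $a_i \le 1$ for all $i$, we have
\[
\frac1k \sum_i a_i \le f\gamma - (1-f)\frac\gamma8 + \frac{\ln k}k.
\]
Comparing this with~\eqref{eqn:average} yields $f \ge \frac1{15} - o(1)$. At most $\frac k{50}$ rows are cleared, so for large $k$ there are at least $\frac k{25}$ rows that are not cleared and that satisfy $a_i \ge -\frac\gamma8$. If such a row is hidden, then the unseen part of $R_i\y$ is symmetric about $0$. By~\eqref{eqn:posterior}, each of these rows therefore satisfies $R_i \y \ge -\frac\gamma8$ with probability at least $\frac{\sqrt s}{4k}$. The probability that none of them does is at most $\exp(-\sqrt s/100)$, which tends to $0$.
\end{proof}

By Lemma~\ref{lem:value} and inequality~\eqref{eqn:value}, with high probability every $\epsilon$-Nash equilibrium satisfies $\max_i R_i \y \le -\frac\gamma2 + 2\epsilon = -\frac\gamma4$. So Lemma~\ref{lem:beaten} shows that our deterministic algorithm fails with high probability. None of the estimates depend on the algorithm. By averaging over its random choices, the same conclusion holds for any randomized algorithm that makes at most $b \cdot k$ queries. Finally, for large $k$ we have $s \ge \sqrt{\epsilon^{-1}\ln k}$, and so $b = \Omega(\epsilon^{-2} \log \frac{\log k}\epsilon)$. This gives our first main result.

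\begin{theorem}
\label{thm:lower}
Fix $\eta \in (0,\frac12)$. For $k^{-1/2+\eta} \le \epsilon \le 2^{-14}$, the randomized query complexity of finding an $\epsilon$-Nash equilibrium of a $k \times k$ zero-sum game is $\Omega(\frac k{\epsilon^2} \log \frac{\log k}\epsilon)$, even if all payoffs lie in $\{-1,1\}$.
\end{theorem}

\section{Regret minimization with sleeping rows}
\label{sec:regret}

We now move on to upper bounds. In this section we give a procedure for a single player, which will be used in both Section~\ref{sec:upper} and Section~\ref{sec:mdl}.

The procedure has noisy query access to a matrix $M \in [-1,1]^{m \times n}$, where $m, n \ge 2$. In each round $t$, it announces a distribution $\x^t$ over the rows, and an \emph{opponent} then announces a column $j_t$. The opponent may be adaptive. More precisely, $j_t$ may be any function of $\x^1, \dots, \x^t$ and of a random seed that is independent of the procedure's random choices and of the noise in its queries.

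\subsection{The procedure}

Let $\epsilon \in (0, \frac14]$, and define
\[
T = \left\lceil \frac{\ln (mn)}{\epsilon^2} \right\rceil, \qquad p = \min\left\{1, \frac{21 \ln T}{\epsilon^2 T}\right\}.
\]
Note that $T \ge 22$ and $\epsilon T \ge 2$. Every row is either \emph{awake} or \emph{asleep}. At the start, row $1$ is awake, and each other row is independently awake with probability $p$. Every row has a weight $w_i$, which is initially $1$. For $t = 1, \dots, T$, we carry out the following steps.
\begin{enumerate}
\item Announce the distribution $\x^t$ over the awake rows that is proportional to their weights, and receive the column $j_t$.
\item For every awake row $i$, query $(i, j_t)$ and call the answer $r_{i,t}$. Let $g_t = \sum_i \x^t_i \, r_{i,t}$, and let $G(t) = g_1 + \dots + g_t$.
\item For every awake row $i$, multiply $w_i$ by $1 + \epsilon(r_{i,t} - g_t)$.
\item For every sleeping row $i$, independently with probability $p$, query $(i, j_t)$. Let $\hat S_i(t)$ be $\frac1p$ times the sum of the answers received for row $i$ in this step during rounds $1, \dots, t$.
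\item Wake every sleeping row $i$ that satisfies $\hat S_i(t) > G(t) + 8\epsilon T$. It stays awake in all later rounds.
\end{enumerate}

Let $S_i(t) = M_{i,j_1} + \dots + M_{i,j_t}$ be the true total payoff of row $i$, so that $\hat S_i(t)$ is an estimate of $S_i(t)$. We set $S_i(0) = \hat S_i(0) = G(0) = 0$. Let $\tau_i$ be the last round during which row $i$ is asleep, with $\tau_i = 0$ if it is awake from the start.

\subsection{Bounding the regret and the number of queries}

Our first lemma is the usual regret bound, which applies to each row from the moment that it wakes.

\begin{lemma}
\label{lem:awake}
With probability at least $1 - \frac1m$, every row $i$ and every $t \ge \tau_i$ satisfy
\[
S_i(t) - G(t) \le S_i(\tau_i) - G(\tau_i) + 7\epsilon T.
\]
\end{lemma}
\begin{proof}
By the definition of $g_t$, Step~3 does not change the total weight, so we always have $w_i \le m$. Since $|\epsilon(r_{i,t} - g_t)| \le 2\epsilon \le \frac12$, and since $\ln(1+z) \ge z - z^2$ for $|z| \le \frac12$, we obtain
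\[
\epsilon \sum_{u = \tau_i + 1}^{t} (r_{i,u} - g_u) - 4\epsilon^2 T \le \ln m \le \epsilon^2 T.
\]
So the sum is at most $5\epsilon T$. It remains to account for the noise. By~\eqref{eqn:azuma}, the probability that $\sum_{u=\tau_i+1}^t (M_{i,j_u} - r_{i,u})$ exceeds $2\epsilon T$ for some $t$ is at most $\exp(-2\epsilon^2 T) \le m^{-2}$. We finish with a union bound over the rows.
\end{proof}

We say that row $i$ is \emph{ahead} at time $t$ if $S_i(t) > G(t) + 7\epsilon T$. The rows that get ahead play the role of the hidden rows in Section~\ref{sec:lower}. The next lemma shows that there are few of them.

\begin{lemma}
\label{lem:ahead}
The expected number of rows that are ever ahead is at most $\min\{m, T^4\} + 2$.
\end{lemma}
\begin{proof}
Let $N = \lceil ((T+1)\ln n + \ln m)/p \rceil$. Since $\ln(mn)$ and $\frac1p$ are both at most $\epsilon^2 T$, we have $N \le T^3$. We may assume that $N \le m$, since otherwise the claim is trivial.

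Fix a sequence of at most $T$ columns, and rank the rows by their total payoff against it, breaking ties by index. The probability that none of the top $N$ rows is awake at the start is at most $e^{-pN} \le n^{-(T+1)}/m$. There are at most $n^{T+1}$ sequences. So, with probability at least $1 - \frac1m$, for \emph{every} sequence one of its top $N$ rows is awake at the start.

Suppose that this event and the event of Lemma~\ref{lem:awake} both occur. Then a row that is awake at the start is never ahead. The rows that are ahead at time $t$ form an initial segment of the ranking for $j_1, \dots, j_t$, so there are fewer than $N$ of them. Hence at most $TN \le T^4$ rows are ever ahead. The two events fail with total probability at most $\frac2m$, which contributes at most $2$ to the expectation.
\end{proof}

Each estimate $\hat S_i$ is wrong with probability $T^{-O(1)}$, and so many estimates may be wrong. An underestimate only does harm if its row gets ahead. However, we cannot just take a union bound over the rows that get ahead, because the estimates influence which rows those are. We deal with this by leaving out one row at a time.

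\begin{lemma}
\label{lem:asleep}
With probability at least $1 - \frac5{T^2}$, every row $i$ satisfies $S_i(\tau_i) \le G(\tau_i) + 10\epsilon T$. Moreover, the expected number of rows woken in Step~5 is at most $\frac{2m}{T^6} + \min\{m, T^4\} + 2$.
\end{lemma}
\begin{proof}
If $p = 1$ then no row ever sleeps, so assume that $p < 1$. We may suppose that all randomness is drawn in advance, as independent seeds. There is a seed for the initial awake set, a seed for the opponent, and, for each row and each round, one seed for Step~2 and another for Step~4.

Fix a row $i$. The \emph{shadow run} for $i$ uses the same seeds as the real run, but Step~5 is never applied to row $i$. If row $i$ is awake from the start, then the shadow run is the real run, and we still compute $\hat S_i$ for the purposes of the analysis. The shadow run has two useful properties:
\begin{itemize}
\item It agrees with the real run during rounds $1, \dots, \tau_i$.
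\item Its columns $j_t$ and its totals $G(t)$ do not depend on the Step~4 seeds of row $i$.
\end{itemize}
We define three events. Let $E_i$ be the event that $|\hat S_i(t) - S_i(t)| > \epsilon T$ for some $t$ in the shadow run. Let $F_i$ be the event that row $i$ is ever ahead in the shadow run. Let $A_i$ be the event that row $i$ is ever ahead in the real run.

Condition on all seeds other than the Step~4 seeds of row $i$. This determines whether $F_i$ occurs. In the shadow run, $\hat S_i(t) - S_i(t)$ is now a sum of $t$ independent terms. Each term has mean $0$, absolute value at most $\frac2p$, and variance at most $\frac1p$. By Bernstein's inequality and a union bound over $t$, the conditional probability of $E_i$ is at most
\[
\theta = 2T \exp(-p\epsilon^2 T/3) = 2T^{-6}.
\]
It follows that
\begin{equation}
\label{eqn:split}
\Pr(F_i \cap E_i) \le \theta \cdot \Pr(F_i) \qquad \text{and} \qquad \Pr(F_i \setminus E_i) \ge \tfrac12 \Pr(F_i).
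\end{equation}

We claim that $F_i \setminus E_i \subseteq A_i$. This is clear if row $i$ is awake from the start. Otherwise, suppose that $F_i$ occurs and $E_i$ does not, and let $t$ be the first time at which row $i$ is ahead in the shadow run. For every $u < t$, the shadow run satisfies $\hat S_i(u) \le S_i(u) + \epsilon T \le G(u) + 8\epsilon T$. So the real run does not wake row $i$ before the end of round $t$. The two runs therefore agree up to time $t$, which proves the claim. Combining the claim with~\eqref{eqn:split} and Lemma~\ref{lem:ahead} gives
\[
\sum_i \Pr(F_i \cap E_i) \le 2\theta \sum_i \Pr(A_i) \le 4T^{-6}(T^4 + 2) \le \frac5{T^2}.
\]

To prove the first statement, it now suffices to show that row $i$ satisfies the stated inequality whenever $F_i \cap E_i$ does not occur. We may assume that $\tau_i \ge 1$. If $F_i$ does not occur, then row $i$ is not ahead at time $\tau_i$, and we are done. If $E_i$ does not occur, then we use the fact that row $i$ was not woken before round $\tau_i$. This gives
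\[
S_i(\tau_i - 1) \le \hat S_i(\tau_i - 1) + \epsilon T \le G(\tau_i - 1) + 9\epsilon T.
\]
One further round increases $S_i - G$ by at most $2 \le \epsilon T$, as required.

For the second statement, suppose that row $i$ is woken in Step~5 and that $E_i$ does not occur. Then $S_i(\tau_i) > G(\tau_i) + 7\epsilon T$, and so $A_i$ occurs. Hence the expected number of rows woken is at most $\theta m + \sum_i \Pr(A_i)$, and we apply Lemma~\ref{lem:ahead}.
\end{proof}

Lemmas~\ref{lem:awake} and~\ref{lem:asleep} together bound the regret against every row. It remains to count the queries. In expectation, Step~4 makes at most $pmT$ queries in total. Step~2 makes at most $T$ queries for each row that is ever awake, and the expected number of such rows is at most $pm + \frac{2m}{T^6} + \min\{m, T^4\} + 3$. Since $pT \le 21\epsilon^{-2}\ln T$, we arrive at the following theorem.

\begin{theorem}
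\label{thm:regret}
Against every opponent, with probability at least $1 - \frac1m - \frac5{T^2}$ the procedure achieves
\[
\max_i \sum_{t=1}^T M_{i,j_t} \le G(T) + 17\epsilon T.
\]
The expected number of noisy queries that it makes is $O(\frac{m \ln T}{\epsilon^2} + T \cdot \min\{m, T^4\})$.
\end{theorem}

\section{An $O(\frac{k}{\epsilon^2} \log \frac{\log k}{\epsilon})$ algorithm for zero-sum games}
\label{sec:upper}

Let $R$ be a $k \times k$ zero-sum game, and let $\epsilon \in (0,\frac14]$. We assume that $k \ge 100$, since smaller games can be handled by estimating every entry. Our algorithm plays two copies of the procedure against each other, with $m = n = k$. The row player's copy uses the matrix $R$, and the column player's copy uses the matrix $-R^\top$. In each of the $T$ rounds, we do the following.
\begin{enumerate}
\item The two copies announce distributions $\x^t$ and $\y^t$.
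\item We independently draw a row $i_t$ from $\x^t$ and a column $j_t$ from $\y^t$.
\item We give $j_t$ to the row player's copy, and $i_t$ to the column player's copy.
\end{enumerate}
At the end, we output the empirical distribution $\bar\x$ of $i_1, \dots, i_T$ and the empirical distribution $\bar\y$ of $j_1, \dots, j_T$.

\begin{lemma}
\label{lem:selfplay}
With probability at least $\frac9{10}$, the profile $(\bar\x, \bar\y)$ is a $36\epsilon$-Nash equilibrium of $R$.
\end{lemma}
\begin{proof}
Each copy faces an opponent of the kind allowed in Section~\ref{sec:regret}. Let $g_t$ and $g'_t$ be the numbers computed in Step~2 of the procedure by the row and column player, respectively. By Theorem~\ref{thm:regret}, except with probability $\frac2k + \frac{10}{T^2}$ we have
\[
\max_i R_i \bar\y \le \frac1T \sum_t g_t + 17\epsilon
\qquad \text{and} \qquad
-\min_j (\bar\x R)_j \le \frac1T \sum_t g'_t + 17\epsilon.
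\]
Given the earlier rounds, $g_t$ has mean $\x^t R \y^t$ and $g'_t$ has mean $-\x^t R \y^t$. So $g_t + g'_t$ has mean $0$ and lies in $[-2,2]$. By~\eqref{eqn:azuma}, we have $\sum_t (g_t + g'_t) \le 2\epsilon T$ except with probability $\exp(-\epsilon^2 T/2) \le \frac1k$. Adding the two inequalities gives $\max_i R_i \bar\y - \min_j (\bar\x R)_j \le 36\epsilon$. The total failure probability is at most $\frac3k + \frac{10}{T^2} \le \frac1{10}$.
\end{proof}

We now simplify the query bound of Theorem~\ref{thm:regret}. If $k \ge T^5$, then $T \cdot \min\{k, T^4\} \le k$. Otherwise $\ln k < 5\ln T$, and so $T \cdot k = O(\frac{k \ln k}{\epsilon^2}) = O(\frac{k \ln T}{\epsilon^2})$. In both cases the expected number of queries is $O(\frac{k \ln T}{\epsilon^2})$, and we have $\ln T = O(\log\frac{\log k}\epsilon)$. We stop the algorithm if it exceeds ten times this bound, which by Markov's inequality adds at most $\frac1{10}$ to the failure probability. Finally, we replace $\epsilon$ by $\frac\epsilon{36}$. Together with Theorem~\ref{thm:lower}, this proves our second main result.

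\begin{theorem}
\label{thm:main}
For every $\epsilon \in (0,\frac14]$, an $\epsilon$-Nash equilibrium of a $k \times k$ zero-sum game can be found with probability at least $\frac23$ using $O(\frac k{\epsilon^2} \log\frac{\log k}\epsilon)$ noisy queries. Consequently, for every fixed $\eta > 0$ and all $k^{-1/2+\eta} \le \epsilon \le 2^{-14}$, the randomized query complexity of finding an $\epsilon$-Nash equilibrium of a zero-sum game is
\[
\Theta\left(\frac k{\epsilon^2} \cdot \log\frac{\log k}\epsilon\right).
\]
\end{theorem}

\section{An improved algorithm for multi-distribution learning}
\label{sec:mdl}

In this section, we are given a finite class $\hyp$ with $|\hyp| \ge 2$, a loss function $\ell(h,z) \in [0,1]$, and the ability to draw samples from each of $m$ unknown distributions $D_1, \dots, D_m$. Define
\[
M_{i,h} = \E_{z \sim D_i}[\ell(h,z)] \qquad \text{and} \qquad \opt = \min_{h \in \hyp} \max_i M_{i,h}.
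\]
The task is to output a distribution $\y$ over $\hyp$ such that $\max_i M_i \y \le \opt + \epsilon$, with probability at least $\frac9{10}$. We will use the following result.

\begin{theorem}[\cite{HJZ22}]
\label{thm:hjz}
This task can be solved with $O(\epsilon^{-2}(\log|\hyp| + m\log m))$ samples. In the worst case it requires $\Omega(\epsilon^{-2}(\log|\hyp| + m\log\min\{m, \log|\hyp|\}))$ samples.
\end{theorem}

One sample from $D_i$ answers a noisy query in row $i$ of $M$. So we can run the procedure of Section~\ref{sec:regret} on $M$, with $n = |\hyp|$. Our opponent runs the exponential weights algorithm over $\hyp$. In round $t$ it holds a distribution $\y^t$, and it announces a hypothesis $h_t$ drawn from $\y^t$. It then draws $i_t$ from $\x^t$, draws a fresh sample $z_t$ from $D_{i_t}$, and updates its weights with the loss vector $\ell_t = \ell(\cdot, z_t)$. We output the empirical distribution $\bar\y$ of $h_1, \dots, h_T$.

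\begin{lemma}
\label{lem:mdl}
If $m \ge T^5$, then this algorithm draws $O(\frac{m \ln T}{\epsilon^2})$ samples in expectation. With probability at least $\frac{19}{20}$, it achieves $\max_i M_i \bar\y \le \opt + 20\epsilon$.
\end{lemma}
\begin{proof}
The opponent draws $T \le m$ samples, so the first claim follows from Theorem~\ref{thm:regret}. For the second claim, let $h^*$ attain $\opt$. The regret bound for exponential weights~\cite[Theorem~2.2]{CL06} gives
\[
\sum_t \big(\y^t \cdot \ell_t - \ell_t(h^*)\big) \le \sqrt{\tfrac12 T \ln|\hyp|} \le \epsilon T.
\]
Given the earlier rounds, both $g_t$ and $\y^t \cdot \ell_t$ have mean $\x^t M \y^t$, and $\ell_t(h^*)$ has mean at most $\opt$. Therefore $Z_t = g_t - \y^t \cdot \ell_t + \ell_t(h^*) - \opt$ has mean at most $0$, and it lies in an interval of length at most $4$. By~\eqref{eqn:azuma}, we have $\sum_t Z_t \le 2\epsilon T$ except with probability $m^{-1/2}$. In that case $G(T) \le T \cdot \opt + 3\epsilon T$, and the claim follows from Theorem~\ref{thm:regret}. The total failure probability is at most $m^{-1/2} + \frac1m + \frac5{T^2} \le \frac1{20}$.
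\end{proof}

If $m \ge T^5$, then we use this algorithm, and we stop it if it exceeds twenty times its expected sample bound. If $m < T^5$, then $\log m = O(\log T)$, and we use the algorithm of Theorem~\ref{thm:hjz} instead. After rescaling $\epsilon$, we obtain the following theorem.

\begin{theorem}
\label{thm:mdl}
Multi-distribution learning with $m$ distributions and a finite class $\hyp$ can be solved with
\[
O\left(\frac1{\epsilon^2}\left(\log|\hyp| + m \log\min\left\{m, \frac{\log(m|\hyp|)}\epsilon\right\}\right)\right)
\]
samples. For every constant $c > 0$, this matches the lower bound of Theorem~\ref{thm:hjz} whenever $\log|\hyp| \ge (\frac{\log m}\epsilon)^c$.
\end{theorem}

\section{Conclusion}

We have determined the randomized query complexity of zero-sum games up to a constant factor, for all $\epsilon$ between $k^{-1/2+\eta}$ and a small constant. The algorithm of Grigoriadis and Khachiyan is optimal at the polynomially small end of this range. For constant $\epsilon$, its factor of $\log k$ can be reduced to $\log\log k$, and no further. In both bounds, the extra factor is the logarithm of the number of hidden strategies that can matter at the same time.

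Some questions remain. When $\epsilon$ is $k^{-1/2+o(1)}$, our lower bound implies that the query complexity is $k^{2-o(1)}$, but we do not determine it up to a constant factor. The obstacle is the union bound in Lemma~\ref{lem:spread}. At the other end of the range, we do not know the largest constant $\epsilon$ for which a superlinear number of queries is needed. For multi-distribution learning, a gap remains when $\log|\hyp|$ is very small compared with $\frac{\log m}\epsilon$. Finally, it would be interesting to know whether sleeping rows can give a similar saving for the Euclidean problems of Clarkson, Hazan, and Woodruff, such as linear classification.

\appendix

\section{A lower bound on the tail of a biased sum}
\label{app:anti}

Here we prove Lemma~\ref{lem:anti}. The first part uses the fourth moment method~\cite{B97}, and the second part follows from it by a change of measure.

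\begin{proof}[Proof of Lemma~\ref{lem:anti}]
We prove the first claim in a slightly stronger form. Let the $Z_j$ have possibly different means $\mu_j \in [-\frac12, \frac12]$, and let $W' = \sum_j \y_j (Z_j - \mu_j)$. We may assume that $W'$ is not identically zero. The variance of $Z_j$ is $1 - \mu_j^2$, and its fourth central moment is $(1-\mu_j^2)(1 + 3\mu_j^2) \le 3(1-\mu_j^2)^2$. Expanding the fourth power gives $\E[W'^4] \le 3\E[W'^2]^2$. By H\"older's inequality,
\[
\E[|W'|]^2 \ge \frac{\E[W'^2]^3}{\E[W'^4]} \ge \frac{\E[W'^2]}3.
\]
Since $W'$ has mean $0$, the Cauchy--Schwarz inequality gives
\[
\E[|W'|]^2 = 4\E[\max\{W', 0\}]^2 \le 4\E[W'^2] \cdot \Pr(W' \ge 0).
\]
Hence $\Pr(W' \ge 0) \ge \frac1{12}$.

For the second claim, let $P$ be the distribution of $(Z_1, \dots, Z_n)$. Let $P'$ be the product distribution obtained by raising the mean of each $Z_j$ with $j \in J$ to $\mu + \lambda$. Let $A$ be the event that $W \ge \lambda \cdot \y(J)$. Under $P'$, this is the event that $W' \ge 0$, and so $P'(A) \ge \frac1{12}$. Bounding the relative entropy of each coordinate by its $\chi^2$-divergence gives
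\[
\mathrm{KL}(P' \,\|\, P) \le \frac{\lambda^2 |J|}{1 - \mu^2} \le \frac{16}{15}\lambda^2 |J|.
\]
The data processing inequality gives $\mathrm{KL}(P' \,\|\, P) \ge P'(A) \ln\frac1{P(A)} - \ln 2$. Therefore
\[
\ln\frac1{P(A)} \le 12\left(\frac{16}{15}\lambda^2|J| + \ln 2\right) \le 13(\lambda^2|J| + 1). \qedhere
\]
\end{proof}

\end{document}
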